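\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\rH}{\mathrm H}
\newcommand{\R}{\mathrm R}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\K}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\wX}{\widetilde X}
\newcommand{\wF}{\widetilde F}
\newcommand{\pD}{{}^{\mathrm p}D}
\newcommand{\pH}{{}^{\mathrm p}\mathcal H}
\newcommand{\an}{\mathrm{an}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\colim}{colim}

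\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}
\newtheorem*{claim}{Claim}

\begin{document}
\title{Sousperfectoid Affinoids And Log Canonical Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a normal $\Q$-Gorenstein affinoid algebra over a perfectoid or discretely valued extension of $\Q_p$ is sousperfectoid if and only if it is log canonical. This holds for every prime $p$ and in every dimension.
\end{abstract}

\section{Introduction}

There are two main ways to prove that a Huber ring is sheafy. The first uses finiteness. It goes back to Tate and Huber, and Zavyalov \cite{Z} extended it to all strongly rigid-noetherian rings. The second uses uniformity \cite{BV}. Its most useful form is due to Hansen and Kedlaya \cite{HK}, \cite[\S6.3]{SW}: a complete Tate ring $A$ is \emph{sousperfectoid} if there is a continuous map $A\to R$ to a perfectoid Tate ring that has a continuous $A$-linear left inverse. Such rings are stably uniform, and hence sheafy. Unlike noetherian rings, they are also stable under products with perfectoid spaces over a perfectoid field. \smallskip

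It is natural to ask where the two classes meet, and first of all which affinoid algebras are sousperfectoid. The basic examples are \'etale over a torus, and have an explicit splitting. In characteristic $p$ the question is about Frobenius splitting, so the answer depends on arithmetic. For instance, the cone over an elliptic curve is Frobenius split only when the curve is ordinary. We show that over a $p$-adic field the answer is purely geometric.

\begin{thm}\label{thm:A}(Theorems~\ref{thm:split} and~\ref{thm:converse}) Let $K$ be a complete extension of $\Q_p$ that is perfectoid or discretely valued, and let $A$ be a normal $K$-affinoid algebra.
\begin{enumerate}
\item If $A$ is of log canonical type (see Definition~\ref{defn:lc}), then $A$ is sousperfectoid.
\item If $A$ is sousperfectoid, then every reflexive pluricanonical form on $\Spec A$ has at most logarithmic poles along every divisor over $\Spec A$.
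\end{enumerate}
In particular, a normal $\Q$-Gorenstein $A$ is sousperfectoid if and only if it is log canonical.
\end{thm}

For example, if $d\geq2$, then $K\langle T_0,\dots,T_d\rangle/(T_0^e+\dots+T_d^e)$ is sousperfectoid exactly when $e\leq d+1$, whatever $p$ is. We do not assume that $A$ is Cohen--Macaulay, or that its singularities are isolated or algebraizable.

\begin{cor}\label{cor:surface} For $K$ as above, a normal $K$-affinoid algebra of dimension $2$ is sousperfectoid if and only if it is log canonical.
\end{cor}

\begin{cor}\label{cor:local} Let $K$ be as above. For normal $\Q$-Gorenstein $K$-affinoid algebras, being sousperfectoid is local on the adic spectrum. If $K$ is perfectoid and $A$ is of log canonical type, then $A\widehat\otimes_KS$ is stably uniform and sheafy for every sousperfectoid Banach $K$-algebra $S$.
\end{cor}

The main work is in Theorem~\ref{thm:A}(1). We deduce it from the following formula, which has no hypothesis on the canonical divisor.

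\begin{thm}\label{thm:B}(Theorem~\ref{thm:main} and Lemmas~\ref{lemma:kummer}, \ref{lemma:upper}) Let $A$ be a normal affinoid domain of dimension $d$ over a perfectoid field of characteristic $0$. Let $\wX\to\Spec A$ be a log resolution that is an isomorphism over the regular locus, with reduced exceptional divisor $E$. Then there is a perfectoid $A$-algebra $R$ such that
\[
\operatorname{Im}\left(\Hom^{\mathrm{cont}}_A(R,\omega_A)\xrightarrow{\ \varphi\mapsto\varphi(1)\ }\omega_A\right)=\rH^0\big(\wX,\Omega^d_{\wX}(\log E)\big).
\]
For every other perfectoid $A$-algebra, the left side is contained in the right side.
\end{thm}

Let us explain the proof. The ring $R$ is the completion of a tower of finite \'etale covers, so we need forms on these covers that are compatible under traces and uniformly bounded. We obtain them from the top cohomology of $Q\otimes\hO^+$, where $Q$ is a constructible complex satisfying the perverse support condition. Traces are almost surjective on this group. \smallskip

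The difficulty is that the complex $\R j_*\Z_p$, which accounts for logarithmic forms, does not satisfy the support condition. We have to show that its perverse truncation still accounts for all of them. A cyclic cover reduces this to a statement about residues on a single projective fibre of the resolution. There we use nearby cycles to show that the obstruction has too small a Hodge--Tate weight (see Appendix~\ref{app}). \smallskip

The closest earlier work is the theory of perfectoid pure singularities of Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite{Pure}; see \cite{Pairs} for pairs. They show that a normal $\Q$-Gorenstein perfectoid pure ring becomes log canonical after inverting $p$ \cite[Theorem C]{Pure}, in analogy with \cite{HW}. Theorem~\ref{thm:A}(2) is a variant of this result, and our proof follows their use of cyclic covers. Theorem~\ref{thm:A}(1) gives the converse implication on the generic fibre. In \cite{Test}, the same authors recover multiplier ideals from the tower of \emph{all} finite covers, and Theorem~\ref{thm:B} is a log canonical counterpart. The idea of controlling such towers by perverse sheaves comes from \cite{Bh, Test}. In particular, Lemma~\ref{lemma:vanishing} is a form of the right $t$-exactness of the Bhatt--Lurie Riemann--Hilbert functor. \smallskip

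We do not treat non-normal algebras. For non-$\Q$-Gorenstein algebras of dimension at least $3$, the two conditions in Theorem~\ref{thm:A} leave a gap. We also give no bound on the norm of the splitting, so we make no claim about the perfectoid purity of $A^\circ$.

\section{Logarithmic Forms}

We fix a complete rank-one extension $K$ of $\Q_p$ with completed algebraic closure $C$. Normal affinoid algebras are finite products of domains. So we let $A$ be a normal $K$-affinoid domain of dimension $d$, and set $X=\Spec A$ and $X^{\an}=\Spa(A,A^\circ)$. All differentials are continuous differentials over $K$, and $\omega_A$ is the module of $d$-forms on $X_{\reg}$. The scheme $X$ is excellent of characteristic $0$, so projective log resolutions exist \cite{Te}. They remain log resolutions after extending $K$ or passing to an affinoid subdomain.

\begin{defn} Let $v$ be the normalized valuation of a prime divisor over $X$, and let $\theta$ be a rational $n$-canonical form. The \emph{logarithmic order} of $\theta$ is $\lambda_v(\theta)=1+\ord_v(\theta)/n$. We say that $\theta$ has at most a logarithmic pole along $v$ if $\lambda_v(\theta)\geq0$. \smallskip

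For a dense open $U\subset X_{\reg}$, we write $W(U)$ for the module of $d$-forms $w$ on $U$ such that $\lambda_v(w)\geq0$ for all $v$.
\end{defn}

\begin{rmk}\label{rmk:log} We use the following standard facts (see \cite[Chapter 2]{Ko}).
\begin{enumerate}
\item If $\wX$ is regular and $E$ is a simple normal crossings (snc) divisor, then sections of $\Omega^d(\log E)^{\otimes n}$ satisfy $\lambda_v\geq0$ for all $v$ with center on $\wX$. So $W(U)=\rH^0(\wX,\Omega^d(\log E))$ if $\wX\to X$ is a log resolution that is an isomorphism over $U$ and $E=\wX\setminus U$. In particular, $W(U)$ is a finite torsion-free $A$-module.
\item Let $X'\to X$ be a finite surjection of normal integral schemes. If $v'$ lies over $v$ with ramification index $e(v')$, then $\lambda_{v'}(\theta)=e(v')\lambda_v(\theta)$. For a $d$-form $w'$ on $X'$, it follows that
\[
\lambda_v(\Tr w')\geq\min_{v'|v}\lambda_{v'}(w')/e(v').
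\]
\end{enumerate}
\end{rmk}

\begin{defn}\label{defn:lc} We say that $A$ is \emph{of log canonical type} if every closed point of $X$ has a neighborhood $X_1$ and a nonzero rational $n$-canonical form $\theta$ with the following properties: $\Delta=-\dv(\theta)/n$ is effective on $X_1$, and $\lambda_v(\theta)\geq0$ for all $v$ with center on $X_1$. It is \emph{log canonical} if we can always take $\Delta=0$. It is \emph{$\Q$-Gorenstein} if some reflexive power $\omega_A^{[n]}$, $n\geq1$, is invertible.
\end{defn}

The number $\lambda_v(\theta)$ is the log discrepancy of $(X_1,\Delta)$ at $v$, so these are the usual notions.

\begin{defn} A \emph{tower} over $A$ is a sequence $A=A_0\to A_1\to\cdots$ of faithfully flat finite \'etale maps. Its \emph{completion} $R$ is the completion of $\bigcup A_k$ for the spectral norm. We set
\[
T(U)=\{\varphi(1)\mid\varphi\colon R\to W(U)\text{ is continuous and $A$-linear}\}.
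\]
This is an $A$-submodule of $W(U)$.
\end{defn}

We need the following results of Bhatt and Scholze.

\begin{thm}\label{thm:BS}\cite[Theorems 7.4 and 10.11, Remark 7.5]{BS} Let $V'\to V$ be a finite morphism of $K$-affinoid spaces, and let $Y$ be an affinoid perfectoid space over $V$. Then the fibre product of diamonds $Y'=Y\times_VV'$ is affinoid perfectoid. If $V'\to V$ is a closed immersion, then $\cO^+(Y)\to\cO^+(Y')$ is almost surjective.
\end{thm}

\begin{lemma}\label{lemma:kummer} If $K$ is perfectoid, then $A$ has a tower with perfectoid completion.
\end{lemma}
\begin{proof}
Embed $X^{\an}$ as a closed subspace of a polydisc $B$, and identify $B$ with the rational subset $\{|T_i-1|\leq|p|\}$ of a torus. Adjoining the $p^k$-th roots of the $T_i$ gives a tower over $B$ with affinoid perfectoid limit $B_\infty$. The completion of the induced tower over $A$ is uniform, and $\cO(B_\infty)$ has dense image in it. So it is perfectoid by \cite[Theorem 3.6.17]{KL}.
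\end{proof}

\section{Forms Attached To Constructible Complexes}

In this section $K=C$ and $d\geq1$. We trivialize $\Z_p(1)$, and we do almost mathematics with respect to the maximal ideal of $\cO_C$. \smallskip

Let $V$ be a smooth rigid space of pure dimension $e$, and let $\nu$ be the projection from its pro-\'etale site to its \'etale site. There are multiplicative isomorphisms $\R^i\nu_*\hO\simeq\Omega^i_V$ that take the Kummer class $\{u\}$ of a unit to $\dlog u$ \cite[Proposition 3.23, Lemma 3.24]{S2}. They give an edge map
\[
h\colon\rH^e(V,\hO)\to\Omega^e(V),
\]
which is an isomorphism if $V$ is affinoid.

\begin{defn} Let $V$ be a quasi-compact separated rigid space with a map to a $C$-scheme $S$, and let $G\in D^b_c(S,\Z_p)$. Let $G_n$ be the pullback of $G\otimes^L\Z/p^n$ to $V$. We set
\[
\HH^i_+(V,G)=\rH^i\Big(\R\lim_n\R\Gamma\big(V_{\text{\'et}},G_n\otimes^L_{\Z/p^n}\cO^+/p^n\big)\Big),\qquad\HH^i(V,G)=\HH^i_+(V,G)[1/p].
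\]
\end{defn}

These are cohomological functors of $G$ with values in $\cO^+(V)$-modules, and $\HH^i(V,\Z_p)=\rH^i(V,\hO)$. They are compatible with direct images along a finite morphism $f$, because $f^{-1}(\cO^+/p^n)\to\cO^+/p^n$ is an isomorphism on geometric stalks. \smallskip

We use the perverse $t$-structure on $D^b_c(X,\Z_p)$ \cite{BBD, ILO}. Thus $G\in\pD^{\leq d}$ means that $\dim\supp\mathcal H^i(G)\leq d-i$ for all $i$.

\begin{lemma}\label{lemma:vanishing} If $G\in\pD^{\leq d}(X,\Z_p)$, then $\HH^i_+(X^{\an},G)$ is almost zero for $i>d$. This also holds with $A$ replaced by any $C$-affinoid algebra.
\end{lemma}
\begin{proof}
First let $G$ be a constructible $\mathbf F_p$-sheaf with support of dimension $e$. We claim that $\rH^i(X^{\an},G\otimes\cO^+/p)$ is almost zero for $i>e$. By Noether normalization of the support, we may assume that $X^{\an}$ is an $e$-dimensional polydisc $B$. The cover $B_\infty\to B$ from Lemma~\ref{lemma:kummer} is a $\Z_p^e$-torsor. So it suffices to show that $\rH^i(B_\infty,G\otimes\cO^+/p)$ is almost zero for $i>0$.

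This property is stable under extensions and direct summands. Every constructible sheaf is obtained by these operations from sheaves $f_*j_!\mathbf F_p$, with $f$ finite and $j$ an open immersion. Indeed, we stratify, make each local system unipotent on a cover of degree prime to $p$, and extend that cover to a finite morphism. For $f_*j_!\mathbf F_p$, the property follows from Theorem~\ref{thm:BS} and the almost acyclicity of $\cO^+/p$ on affinoid perfectoid spaces. \smallskip

Now let $G\in\pD^{\leq d}$. Each $G\otimes^L\Z/p^n$ satisfies the same support condition. By the claim, $\R\Gamma(X^{\an},G_n\otimes^L\cO^+/p^n)$ is almost concentrated in degrees $\leq d$. The case $n=1$ shows that the transition maps on $\rH^d$ are almost surjective. Hence their $\lim^1$ is almost zero, and the lemma follows.
\end{proof}

\begin{setup}\label{setup} Fix a dense open $j\colon U\to X$ contained in $X_{\reg}$, and a closed point $x\notin U$ with maximal ideal $\m$. Choose a log resolution $\pi\colon\wX\to X$ that is an isomorphism over $U$, such that $E=\wX\setminus U=\bigcup E_i$ is an snc divisor and $\m\cO_{\wX}=\cO(-\sum a_iE_i)$. Put $D=\pi^{-1}(x)_{\mathrm{red}}$ and $E_I=\bigcap_{i\in I}E_i$. \smallskip

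We call $I$ \emph{vertical} if $a_i>0$ for some $i\in I$. In this case $E_I\subset D$ is empty or smooth and projective over $C$ of dimension $d-|I|$. We order the indices and use this order for all products and for the iterated residues $\Res_I$ along $E_I$. Finally, for $\tilde\jmath\colon U\to\wX$, we set
\[
\wF=\R\tilde\jmath_*\Z_p,\qquad F=\R j_*\Z_p=\R\pi_*\wF,\qquad Q={}^{\mathrm p}\tau^{\leq d}F.
\]
By purity \cite[Exp.~XVI]{ILO}, we have $\mathcal H^b(\wF)=\bigoplus_{|I|=b}\Z_{p,E_I}(-b)$. The generators are the products of the Kummer classes of local equations.
\end{setup}

A class $\xi\in\HH^d(X^{\an},F)$ restricts to a class in $\rH^d(V,\hO)$ for each affinoid $V\subset U^{\an}$. So it defines a $d$-form $h(\xi)$ on $U^{\an}$. \smallskip

We call an affinoid $V\subset\wX^{\an}$ a \emph{chart} if it lies over an affine open of $\wX$, and there are $t_1,\dots,t_d\in\cO^+(V)$ such that the $dt_i$ form a basis of $\Omega^1_V$ and $E\cap V=\{t_1\cdots t_c=0\}$. Charts cover $\wX^{\an}$. Let $Z=\{t_1=\dots=t_c=0\}$. On $\Spec\cO(V)$, projection to the top cohomology sheaf gives a map $\rho\colon\wF\to\Z_{p,Z}[-c]$.

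\begin{lemma}\label{lemma:residue} Let $V$ be a chart and $\xi\in\HH^d(V,\wF)$. Then $h(\xi)$ extends to a section of $\Omega^d_V(\log E)$, and $\Res_Zh(\xi)=h(\rho(\xi))$. In particular, $h$ defines an $A$-linear map $\HH^d(X^{\an},F)\to W(U)$.
\end{lemma}
\begin{proof}
For $I\subset\{1,\dots,c\}$ with $|I|=b$, consider the cup product
\[
\kappa_I=\prod_{i\in I}\{t_i\}\cdot\prod_{i\notin I}\{1+pt_i\}\in\HH^d(V,\tau^{\leq b}\wF).
\]
We have $\HH^{d-b}(V,\mathcal H^b\wF)=\bigoplus_{|I|=b}\Omega^{d-b}(E_I\cap V)$. The image of $\kappa_I$ is $\bigwedge_{i\notin I}\dlog(1+pt_i)$, which generates the summand indexed by $I$. By induction on $b$, the $\kappa_I$ therefore generate $\HH^d(V,\wF)$ over $\cO(V)$.

The form $h(\kappa_I)$ is the corresponding product of $\dlog$'s, so it has logarithmic poles. If $I\neq\{1,\dots,c\}$, both sides of the residue formula vanish on $\kappa_I$. Otherwise both equal $\bigwedge_{i>c}\dlog(1+pt_i)|_Z$. The last assertion follows from the map $\pi^*F\to\wF$ and relative GAGA for $\pi$ \cite{Kop}.
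\end{proof}

\begin{lemma}\label{lemma:bounded} The image of $\HH^d_+(X^{\an},F)$ in $W(U)$ is bounded.
\end{lemma}
\begin{proof}
Choose $g\neq0$ in $A$ with $\{g\neq0\}\subset U$. For small $\epsilon\in|C^\times|$, the affinoid $V_0=\{|g|\geq\epsilon\}$ contains the Shilov boundary, so $A\to\cO(V_0)$ is an isometry. The module $W(U)$ embeds as a closed submodule of a finite free module. So it suffices to bound the image in $\Omega^d(V_0)$.

Cover $V_0$ by finitely many affinoids $V$, each mapping to a torus by a composition of rational embeddings and finite \'etale maps. Let $V_\infty$ be the induced perfectoid $\Z_p^d$-cover. Then $\HH^d_+(V,\Z_p)$ is almost the module of coinvariants of $\cO^+(V_\infty)$. Up to multiplication by a fixed generator of $\Omega^d(V)$, the map $h$ is induced by the continuous projection $\cO(V_\infty)\to\cO(V)$; see \cite[Lemmas 4.5 and 5.5]{S1} and the proof of \cite[Proposition 3.23]{S2}. So its image is bounded.
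\end{proof}

\begin{lemma}\label{lemma:traces} For every tower over $A$, we have $h(\HH^d(X^{\an},Q))\subset T(U)$.
\end{lemma}
\begin{proof}
Set $X_k=\Spec A_k$ and $M_k=\HH^d_+(X_k^{\an},Q)$. For $f\colon X_{k+1}\to X_k$, the trace $f_*\Z_p\to\Z_p$ is surjective with lisse kernel $L$. The complex $Q\otimes L$ lies in $\pD^{\leq d}$. So Lemma~\ref{lemma:vanishing} shows that the $A_k^\circ$-linear trace $M_{k+1}\to M_k$ is almost surjective.

Choose $\epsilon_k\in\cO_C$ with $|\epsilon_k|<1$ and $\prod|\epsilon_k|>0$. Given $\xi_0\in M_0$, we can inductively find $\xi_k\in M_k$ with $\Tr\xi_{k+1}=\epsilon_k\xi_k$. For $a\in A_k^\circ$, put
\[
\varphi(a)=(\epsilon_0\cdots\epsilon_{k-1})^{-1}\,h\big(\Tr_{X_k/X}(a\xi_k)\big).
\]
This is independent of $k$ and is $A^\circ$-linear. By Lemma~\ref{lemma:bounded}, it is bounded on $\bigcup A_k^\circ$. So it extends to a continuous $A$-linear map $R\to W(U)$ with $\varphi(1)=h(\xi_0)$.
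\end{proof}

Let $W_x(U)\subset W(U)$ be the submodule of forms with $\lambda_v>0$ for all $v$ centered at $x$. It contains $\m W(U)$. By Remark~\ref{rmk:log}(1), it consists of the forms that have no pole along any component of $D$.

\begin{cor}\label{cor:poles} For every tower over $A$, we have $W(U)=T(U)+W_x(U)$.
\end{cor}
\begin{proof}
Say that $w\in W(U)$ has \emph{level $\leq c$} if $\Res_Iw=0$ for all vertical $I$ with $|I|>c$. Every form has level $\leq d$, and forms of level $\leq0$ lie in $W_x(U)$. So, given $w$ of level $\leq c$ with $c\geq1$, it suffices to find $w_1\in T(U)$ such that $w-w_1$ has level $\leq c-1$.

Theorem~\ref{thm:app} gives a class $\zeta\in\rH^d(D,\tau^{\leq c}\wF)\otimes C$ with two properties. First, its image in $\rH^d(F_x)\otimes C$ comes from some $q\in\rH^d(Q_x)\otimes C$. Second, its components $\zeta_I\in\rH^{d-c}(E_I,\Z_p)\otimes C$ satisfy $h(\zeta_I)=\Res_Iw$ for all vertical $I$ with $|I|=c$.

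The fibre of $Q\to x_*Q_x$ is the extension by zero of $Q|_{X\setminus x}$, so it lies in $\pD^{\leq d}$. By Lemma~\ref{lemma:vanishing}, $q$ lifts to some $\xi\in\HH^d(X^{\an},Q)$. Put $w_1=h(\xi)$. This lies in $T(U)$ by Lemma~\ref{lemma:traces}.

Let $I$ be vertical with $|I|\geq c$. Each component of $E_I$ meets a chart $V$ in which the branches of $E$ are exactly the $E_i$ with $i\in I$. The stratum $Z=E_I\cap V$ maps to $x$, so $\rho(\xi)$ is obtained by restricting $\zeta$ to $Z$ and applying $\rho$. It is therefore $\zeta_I|_Z$ if $|I|=c$, and zero if $|I|>c$. By Lemma~\ref{lemma:residue}, we get $\Res_Iw_1=\Res_Iw$ in both cases.
\end{proof}

\section{Sousperfectoid Affinoid Algebras}

The field $K$ is again arbitrary.

\begin{thm}\label{thm:main} For every tower over $A$ and every dense open $U\subset X_{\reg}$, we have $T(U)=W(U)$.
\end{thm}
\begin{proof}
{\it Step 0. We may assume that $K=C$ and $d\geq1$}: The ring $A_C=A\widehat\otimes_KC$ is a product of normal domains, and $W(U_C)=W(U)\widehat\otimes_KC$ by flat base change on a resolution. Let $w\in W(U)$. The theorem over $C$, restricted to $R$, gives a continuous $A$-linear map $\varphi\colon R\to W(U)\widehat\otimes_KC$ with $\varphi(1)=w$.

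The Banach space $R$ is of countable type. So $\varphi$ takes values in $W(U)\widehat\otimes_KL$ for some closed subspace $K\subset L\subset C$ of countable type. The Hahn--Banach theorem for such spaces gives a continuous projection $L\to K$, and we compose $\varphi$ with it. The same theorem settles the case $d=0$. \medskip

{\it Step 1. We reduce to an approximation statement}: Fix a closed point $x\in X$ with maximal ideal $\m$. We allow $x\in U$. Choose $\pi$, $E$ and $a_i$ as in Set-up~\ref{setup} for the open set $U\setminus\{x\}$. For $w\in W(U)$, put
\[
t(w)=\min_{a_i>0}\lambda_{E_i}(w)/a_i.
\]
The finite values of $t$ lie in a discrete subset of $\Q_{\geq0}$. The forms with $t\geq n$ lie in $\rH^0(\wX,\m^n\Omega^d(\log E))$. By \cite[3.3.2]{EGA} and the Artin--Rees lemma, they lie in $\m^{n-n_0}W(U)$ for a fixed $n_0$ and all $n\geq n_0$.

It therefore suffices to find, for each $w\neq0$, a form $w_1\in T(U)$ with $t(w-w_1)>t(w)$. Indeed, iterating gives $W(U)=T(U)+\m^nW(U)$ for every $n$. Then $(W(U)/T(U))_\m=0$ by Nakayama's lemma, and $\m$ is arbitrary.

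If $t(w)=0$, then $x\notin U$, and Corollary~\ref{cor:poles} provides $w_1$. From now on we assume that $t=t(w)>0$. \medskip

{\it Step 2. We pass to a cyclic cover}: Choose an integer $s\geq t$ and general $C$-linear combinations $\ell_1,\dots,\ell_s$ of generators of $\m$. Write $\dv\ell_k=\sum a_iE_i+H_k$ on $\wX$. By Bertini's theorem on the vertical strata, $E+\sum H_k$ is snc along $D$. Since $\pi$ is proper, it is snc over a neighborhood $X_1=\{g\neq0\}$ of $x$. We normalize $g$ so that $g(x)=1$.

Put $f=\ell_1\cdots\ell_s$, and choose a root $u=f^{t/s}$. Let $X'=\Spec A'$ be the normalization of $X$ in the field generated by $u$, and let $\mu$ be its degree. Let $U'$ be the preimage of $U\setminus\{f=0\}$; the cover is \'etale there. We give $A'$ the induced tower, with completion $R'$.

A suitable power of $w/u$ is a pluricanonical form on $\wX$. Its logarithmic order is $\lambda_{E_i}(w)-ta_i\geq0$ along $E_i$, and at least $1-t/s\geq0$ along $H_k$. It has no other poles over $X_1$. By Remark~\ref{rmk:log}, we get $w'=g^Nw/u\in W(U')$ for large $N$. \medskip

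{\it Step 3. We construct $w_1$}: The finitely many points $x'\in X'$ over $x$ lie outside $U'$. Apply Corollary~\ref{cor:poles} at each of them, and combine the results by the Chinese remainder theorem. This gives a continuous $A'$-linear map $\varphi'\colon R'\to W(U')$ such that $\varphi'(1)-w'\in W_{x'}(U')$ for all $x'$. For $r\in R$, define
\[
\varphi(r)=\mu^{-1}\Tr\big(u\,\varphi'(r)\big).
\]
This form is regular on $U\setminus\{f=0\}$. By Remark~\ref{rmk:log}(2), it satisfies $\lambda_v\geq(t/s)v(f)$ for every $v$. In particular, it has no pole along the components of $\{f=0\}$. So $\varphi$ is a continuous $A$-linear map $R\to W(U)$.

Put $w_1=\varphi(1)$. The form $w_1-g^Nw=\mu^{-1}\Tr(u(\varphi'(1)-w'))$ has logarithmic order $>ta_i$ along each $E_i$ with $a_i>0$. Since $1-g^N\in\m$, we conclude that $t(w-w_1)>t$.
\end{proof}

\begin{thm}\label{thm:split} Let $A$ be of log canonical type. Then, for every tower, $A\to R$ has a continuous $A$-linear left inverse. If $K$ is perfectoid or discretely valued, then $A$ is sousperfectoid.
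\end{thm}
\begin{proof}
The elements $\psi(1)$, for continuous $A$-linear maps $\psi\colon R\to A$, form an ideal. We show that this ideal does not vanish at any closed point $x$.

Choose $X_1=\{g\neq0\}\ni x$, $\theta$ and $\Delta$ as in Definition~\ref{defn:lc}. Let $X'=\Spec A'$ be the normalization of $X$ in a finite extension generated by an $n$-th root $\eta$ of $\theta$. Put $U=(X_1)_{\reg}\setminus\supp\Delta$, and let $U'$ be its preimage. Then $U'\to U$ is \'etale and $\eta$ generates $\Omega^d_{U'}$. By Remark~\ref{rmk:log}, we have $g^N\eta\in W(U')$ for large $N$. Theorem~\ref{thm:main}, applied to the induced tower over $A'$, gives $\varphi'\colon R'\to W(U')$ with $\varphi'(1)=g^N\eta$.

For $w\in W(U')$, the function $\Tr(w/\eta)$ is regular on $U$. Along a component $P$ of $\Delta$ with coefficient $\delta>0$, its order is at least $-\lambda_P(\theta)=\delta-1>-1$. So it is regular on $X_1$, by normality. Since $W(U')$ is finitely generated, $w\mapsto g^{N'}\Tr(w/\eta)$ maps it to $A$ for large $N'$. This map is $A$-linear, and hence continuous. The composition $R\to R'\to W(U')\to A$ takes $1$ to a nonzero integer multiple of $g^{N+N'}$. This proves the first assertion. \smallskip

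If $K$ is perfectoid, we conclude by Lemma~\ref{lemma:kummer}. If $K$ is discretely valued, then $K\to C$ has a continuous $K$-linear left inverse, so $A\to A_C$ splits. Since $A_C$ is of log canonical type, we are reduced to the perfectoid case.
\end{proof}

We now turn to the converse.

\begin{lemma}\label{lemma:upper} Let $A\to R$ be a continuous map to a perfectoid Tate ring, and let $\varphi\colon R\to\omega_A$ be $A$-linear. Then $\varphi(1)\in W(X_{\reg})$.
\end{lemma}
\begin{proof}
Let $Z=X\setminus X_{\reg}$. Let $\pi\colon\wX\to X$ be a log resolution that is an isomorphism over $X_{\reg}$, and put $E=\pi^{-1}(Z)_{\mathrm{red}}$. Pass to the associated diamonds. A surjection of qcqs diamonds is a $v$-cover \cite[Lemma 12.11]{S3}. So $\wX\sqcup Z$ covers $X$, and $\wX\times_X\wX$ is covered by the diagonal and $E\times_ZE$. Hence $X$ is the pushout of $Z\leftarrow E\hookrightarrow\wX$ in $v$-sheaves.

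Write $\Gamma(-)=\R\Gamma_v(-,\hO)$. We obtain $A$-linear maps
\[
\R\Gamma(\wX,\cO(-E))\to\fib\big(\Gamma(\wX)\to\Gamma(E)\big)\simeq\fib\big(\Gamma(X)\to\Gamma(Z)\big)\to\Gamma(X)\to R\xrightarrow{\varphi}\omega_A.
\]
On the ideal of $Z$, their composition is multiplication by $\varphi(1)$. Now compose with $\omega_A\to\omega_A^\bullet[-d]$. By Grothendieck duality, the result corresponds to a map $\cO(-E)\to\Omega^d_{\wX}$. This is a section of $\Omega^d(\log E)$ that agrees with $\varphi(1)$ at the generic point.
\end{proof}

\begin{thm}\label{thm:converse} Let $A$ be sousperfectoid. Then $\lambda_v(\theta)\geq0$ for all $v$, all $n\geq1$ and all $\theta\in\omega_A^{[n]}$. In particular, $A$ is log canonical if it is $\Q$-Gorenstein.
\end{thm}
\begin{proof}
Let $\varphi\colon R\to A$ be a splitting with $R$ perfectoid, and put $Y=\Spa(R,R^\circ)$. Let $A'$ be the normalization of $A$ in a finite Galois extension, with group $G$, that contains an $n$-th root $\eta$ of $\theta$. Put $X'=\Spec A'$.

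By Theorem~\ref{thm:BS}, $Y'=Y\times_{X^{\an}}X'^{\an}$ is affinoid perfectoid, say with ring of functions $R'$. The maps $Y'\to Y$ and $G\times Y'\to Y'\times_YY'$ are $v$-covers, so $R'^G=R$. Summation over $G$ thus gives a trace $\Tr\colon R'\to R$ extending the trace of $A'$. Define an $A'$-linear map
\[
\varphi'\colon R'\to\Hom_A(A',A),\qquad\varphi'(r)(a)=\varphi(\Tr(ar)).
\]
The trace pairing identifies the target with the inverse different $\mathfrak d^{-1}$, and then $\varphi'(1)=1$.

Consider a prime divisor of $X'$ with ramification index $e$. Along it, the elements of $\mathfrak d^{-1}$ have order $\geq1-e$. By Remark~\ref{rmk:log}(2), $\eta$ has order $\geq e-1$. So $\mathfrak d^{-1}\eta\subset\omega_{A'}$. Lemma~\ref{lemma:upper}, applied to $r\mapsto\varphi'(r)\eta$, gives $\eta\in W(X'_{\reg})$. Using Remark~\ref{rmk:log}(2) again, we get $\lambda_v(\theta)\geq0$.

If $\omega_A^{[n]}$ is invertible, we apply this to sections that generate it near a given point.
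\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
One direction is Theorem~\ref{thm:split}. Suppose that $A$ is sousperfectoid. On a log resolution, write $K_{\wX}+E=\pi^*K_X+\sum b_iE_i$, using the numerical pullback. Choose an effective exceptional divisor $\sum f_iE_i$ whose negative is $\pi$-ample. For rational $\epsilon>0$, some multiple of $\pi^*K_X-\epsilon\sum f_iE_i$ is globally generated. This gives $\theta\in\omega_A^{[n]}$ with $\lambda_{E_i}(\theta)=b_i+\epsilon f_i$. By Theorem~\ref{thm:converse}, all $b_i$ are nonnegative. So $X$ is numerically log canonical, and such surfaces are log canonical \cite[\S4]{Ta}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Log canonicity is checked on a log resolution, so it is local on $X^{\an}$. The first assertion then follows from Theorem~\ref{thm:A}. For the second, choose split maps $A\to R$ and $S\to P$ to perfectoid $K$-algebras. Then $A\widehat\otimes_KS\to R\widehat\otimes_KP$ is a split map to a perfectoid ring, and we apply \cite[Proposition 6.3.4]{SW}.
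\end{proof}

\appendix
\section{Lifting Residues To The Perverse Truncation}\label{app}

We keep Set-up~\ref{setup}, and invert $p$ in all constructible complexes. Put $\K=\wF|_D$, so that $F_x=\R\Gamma(D,\K)$ by proper base change. There is a spectral sequence
\begin{equation}\label{eq:ss}
\mathrm E_2^{a,b}=\bigoplus_{|I|=b}\rH^a(E_I\cap D,\Q_p)(-b)\Longrightarrow\rH^{a+b}(D,\K).
\end{equation}
For a smooth projective $Z$, we identify $\rH^*(Z,\Q_p)\otimes C$ with $\rH^*(Z^{\an},\hO)$ by the primitive comparison theorem \cite[Theorem 5.1]{S1}.

\begin{thm}\label{thm:app} Let $1\leq c\leq d$ and $r=d-c$. Let $w\in W(U)$ satisfy $\Res_Iw=0$ for all vertical $I$ with $|I|>c$. Then there is a class $\zeta\in\rH^d(D,\tau^{\leq c}\K)\otimes C$ such that:
\begin{enumerate}
\item the image of $\zeta$ in $\rH^d(F_x)\otimes C$ comes from $\rH^d(Q_x)\otimes C$;
\item the components $\zeta_I$ of its image in $\mathrm E_2^{r,c}\otimes C$ satisfy $h(\zeta_I)=\Res_Iw$ for all vertical $I$ with $|I|=c$.
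\end{enumerate}
\end{thm}

The first step of the proof uses Beilinson's construction of unipotent nearby cycles \cite{Be}.

\begin{proof}
{\it Step 1. We give a criterion for (1)}: Choose a general $\ell\in\m$, and write $\dv\ell=\sum a_iE_i+H$. In this step we may shrink $X$ to a Zariski neighborhood of $x$. By Bertini's theorem, we may therefore assume that $E+H$ is snc.

Let $0\to\Q_p\to J_1\to\Q_p(-1)\to0$ be the Kummer local system on $\mathbf G_m$, and put $J_n=\operatorname{Sym}^nJ_1$. These form an increasing system with $J_0=\Q_p$. We pull them back along $\ell$. Let $\wF_n$ be the derived direct image of $J_n$ from $\wX\setminus(E\cup H)$ to $\wX$, and put $\K_n=\wF_n|_D$.

Consider a point of $D\cup H$ that lies on $s$ branches of $E+H$. The stalk of $\wF_n$ there is $\R\Gamma(\Z_p(1)^s,J_n)$. The group acts through the nonzero character $\chi\colon\Z_p(1)^s\to\Z_p(1)$ given by the multiplicities of $\ell$. The module $\colim J_n$ is the space of polynomial functions on $\Z_p(1)$, and the cohomology of an open subgroup with these coefficients is $\Q_p$ in degree $0$. So, on the stratum through our point,
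\begin{equation}\label{eq:psi}
\colim_n\mathcal H^b(\wF_n)={\bigwedge}^b\big(\Q_p(-1)^s/\Q_p(-1)\chi\big).
\end{equation}
The sheaves $\mathcal H^b(\wF_n)$ are lisse on the strata, so this is an isomorphism of ind-sheaves on each stratum. In particular, $\wF\to(\wF_n)_n$ is an ind-isomorphism on cohomology sheaves along $H\setminus D$.

\begin{claim} The kernel of $\rH^d(D,\K)\to\colim_n\rH^d(D,\K_n)$ lies in the image of $\rH^d(Q_x)$.
\end{claim}
\begin{proof}
Let $u\colon\{\ell\neq0\}\to X$ and $i\colon\{\ell=0\}\to X$ be the inclusions. For a constructible complex $G$, put
\[
\Psi_n(G)=i_*i^*\R u_*(u^*G\otimes J_n),\qquad\Phi_n(G)=\operatorname{cone}\big(i_*i^*G\to\Psi_n(G)\big).
\]
There is an exact triangle
\[
u_!(u^*G\otimes J_n/J_0)\to\operatorname{cone}\big(G\to\R u_*(u^*G\otimes J_n)\big)\to\Phi_n(G).
\]
The functors $u_!$ and $\R u_*$ are perverse $t$-exact, by the affine Lefschetz theorem and duality \cite[Exp.~XV, XVII]{ILO}. So $\Phi_n$ has perverse amplitude $[-1,0]$.

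Let $F'={}^{\mathrm p}\tau^{>d}F$, the cone of $Q\to F$. The amplitude bound shows that $\pH^a\Phi_n(F')$ vanishes for $a<d$, and that it is a quotient of $\pH^a\Phi_n(F)$ for $a\geq d$.

By proper base change and the observation about $H\setminus D$, the cohomology sheaves of $(\Phi_n(F))_n$ are ind-zero away from $x$. These complexes are uniformly bounded, so the system itself is ind-zero away from $x$. Hence, for each $n$ and all large $n'$, the image of $\pH^a\Phi_n(F')\to\pH^a\Phi_{n'}(F')$ is supported at $x$. It follows that $\colim_n\rH^b((\pH^a\Phi_n(F'))_x)$ vanishes unless $b=0$ and $a\geq d$. Therefore $\colim_n\rH^{d-1}(\Phi_n(F')_x)=0$, and
\[
\rH^d(F'_x)\to\colim_n\rH^d(\Psi_n(F')_x)
\]
is injective. Since $\Psi_n(F)_x=\R\Gamma(D,\K_n)$, a class in the given kernel maps to zero in $\rH^d(F'_x)$. So it comes from $\rH^d(Q_x)$.
\end{proof}

{\it Step 2. We introduce a Galois action}: Let $\mathbf V\to\wX$ be the total space of $\bigoplus\cO(E_i)\oplus\cO(H)$, with its canonical section $\sigma$. The function $\ell$ trivializes $\cO(\sum a_iE_i+H)$, and so defines a monomial function on $\mathbf V$ whose pullback along $\sigma$ is $\ell$. We can form the analogues of $\wF$ and $\wF_n$ on $\mathbf V$, using the coordinate hyperplanes. By the description of their stalks, they pull back along $\sigma$ to $\wF$ and $\wF_n$. Their formation commutes with restriction to $\mathbf V|_D$, since the hyperplanes form a relative snc divisor and $J_n$ is unipotent.

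Thus the system $\K\to\K_0\to\K_1\to\cdots$ depends only on the projective $C$-scheme $D$, finitely many line bundles with sections on it, and one trivialization. These data, and all the strata in $D$, descend to a finitely generated subfield $k\subset C$. The group $\Gamma=\operatorname{Gal}(\bar k/k)$ then acts on the cohomology groups above, compatibly with \eqref{eq:ss} and \eqref{eq:psi}. \smallskip

Call a finite-dimensional $\Q_p$-representation of $\Gamma$ \emph{negligible} if each of its irreducible constituents occurs in some $\rH^a(S_{\bar k},\Q_p)(-b)$, where $S$ is smooth and projective over $k$ and $\dim S+b<d$. This class is stable under subquotients and extensions. There are two sources of such representations.
\begin{itemize}
\item The summands of \eqref{eq:ss} with $I$ not vertical are negligible. Indeed, $E_I\cap D$ is then an snc variety of dimension $d-|I|-1$, or is empty.
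\item The group $\colim_n\rH^d(D,\K_n)$ is negligible. Indeed, a stratum on $s$ branches has dimension $d-s$ and an snc compactification, and \eqref{eq:psi} vanishes for $b\geq s$.
\end{itemize}
\smallskip

{\it Step 3. We lift classes up to a negligible error}: For the rest of the proof, $I$ and $J$ range over vertical sets with $|I|=c$ and $|J|=c-1$. For $\Lambda=\Q_p$ or $\Lambda=\cO$, let
\[
\delta\colon\bigoplus_J\rH^r(E_J,\Lambda)\to\bigoplus_I\rH^r(E_I,\Lambda)
\]
be the alternating sum of the restriction maps. Denote its cokernel by $P$ for $\Lambda=\Q_p$, and by $N$ for $\Lambda=\cO$. By Poincar\'e duality,
\[
M:=P^\vee(-d)\subset\bigoplus_I\rH^r(E_I,\Q_p)(-c)\subset\mathrm E_2^{r,c}
\]
is the kernel of the alternating sum of the Gysin maps.

The components of $d_2$ between vertical summands are these Gysin maps, up to a common sign. This is the usual local computation for an snc divisor; see \cite[\S3.2]{De1}. So $d_2(M)$ lies in the non-vertical summands, and is negligible.

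Now let $s\geq3$. The representation $M$ is pure of Frobenius weight $r+2c$ \cite{De2}. The vertical part of $\mathrm E_2^{r+s,c-s+1}$ is pure of weight $r+2c+2-s$, which is different. So the image under $d_s$ of the part of $M$ that survives to $\mathrm E_s$ is negligible as well. Hence the subspace $M^\infty\subset M$ of permanent cycles has negligible quotient.

Let $\widetilde M\subset\rH^d(D,\tau^{\leq c}\K)$ be the preimage of $M$. It surjects onto $M^\infty$. Put
\[
\widetilde M'=\ker\Big(\widetilde M\to\colim_n\rH^d(D,\K_n)\Big),
\]
and let $M'\subset M$ be the image of $\widetilde M'$. By Step 2, the quotient $M/M'$ is negligible. By Step 1, every element of $\widetilde M'\otimes C$ satisfies (1). It remains to find $m\in M'\otimes C$ with $h(m_I)=\Res_Iw$ for all $I$. \medskip

{\it Step 4. We show that $N\to P'\otimes C$ is injective, where $P'=M'^\vee(-d)$}: The map in question is induced by $\cO\to\hO$ and the surjection $P\to P'$; we call it $\iota$. The valuation on $k$ need not be discrete, so we argue in a family.

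Choose a smooth integral $\Q$-variety $B$ with function field $k$. After shrinking $B$, we may assume the following. The $E_I$, the $E_J$, and the finitely many varieties $S$ exhibiting $M/M'$ as negligible extend to smooth projective families. The space $N$ extends to a vector bundle $\mathcal N$ whose formation commutes with base change. The representations $P$ and $P'$ then become local systems on $B$. The relative primitive comparison theorem \cite[Corollary 5.11]{S1} gives a map
\[
\iota_B\colon\mathcal N\otimes\hO\to P'\otimes\hO
\]
on the pro-\'etale site of $B_{\Q_p}^{\an}$. Its fibre at the $C$-point given by $k\subset C$ is $\iota$.

Consider a classical point of $B_{\Q_p}^{\an}$. We use the convention that $\Q_p(-1)$ has Hodge--Tate weight $1$. By the Hodge--Tate decomposition, the fibre of $\mathcal N\otimes\hO$ maps isomorphically onto the weight $0$ part of the fibre of $P\otimes\hO$. The weights of $M/M'$ are at most $d-1$. So the weights of $\ker(P\to P')=(M/M')^\vee(-d)$ are at least $1$. Hence $\iota_B$ is injective on the fibres at all classical points.

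The stalks of $P'$ at classical points are quotients of de Rham representations. So $P'$ is a de Rham local system \cite[Theorem 1.5]{LZ}. Let $\mathcal D$ be its associated filtered vector bundle, and put $\cO\mathbb C=\operatorname{gr}^0\cO\mathbb B_{\mathrm{dR}}$. By \cite[\S\S6--7]{S1},
\[
P'\otimes\cO\mathbb C\simeq\bigoplus_i\operatorname{gr}^i\mathcal D\otimes\cO\mathbb C(-i),\qquad\nu_*(P'\otimes\cO\mathbb C)=\operatorname{gr}^0\mathcal D.
\]
Thus $\iota_B\otimes\cO\mathbb C$ comes from a map of vector bundles $\beta\colon\mathcal N\to\operatorname{gr}^0\mathcal D$. Locally, $\cO\mathbb C$ is a polynomial algebra over $\hO$. So $\iota_B$ and $\beta$ are injective on the same fibres. The locus where $\beta$ is not injective on fibres is Zariski closed and has no classical points. It is therefore empty, and $\iota$ is injective. \medskip

{\it Step 5. We conclude by duality}: Let $Z$ be a connected smooth projective $C$-variety of dimension $r$. The isomorphism $\rH^{2r}(Z,\Q_p)\otimes C\simeq\rH^r(Z,\Omega^r)$ identifies the two trace maps up to a nonzero constant depending only on $r$. To see this, pull back along a finite map $Z\to\mathbf P^r$. Moreover, for $\alpha\in\rH^r(Z,\cO)$ and $m\in\rH^r(Z,\hO)$, this isomorphism takes $\alpha\cup m$ to $\alpha\cup h(m)$.

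By Serre duality, we view $N^\vee$ as a subspace of $\bigoplus_I\rH^0(E_I,\Omega^r)$. The previous paragraph shows that $m\mapsto(h(m_I))_I$ maps $M'\otimes C$ to $N^\vee$, and that this map is a nonzero multiple of the transpose of $\iota$. By Step 4, it is surjective.

It remains to check that $(\Res_Iw)_I$ lies in $N^\vee$. These forms are regular, because the deeper residues of $w$ vanish. For each $J$, the forms $\Res_Iw$ with $I\supset J$ are, up to the signs occurring in $\delta$, the residues of the logarithmic form $\Res_Jw$ on $E_J$. By the residue exact sequence, the alternating sum of their Gysin images in $\rH^1(E_J,\Omega^{r+1})$ is zero. These Gysin maps are Serre dual to the restriction maps on $\rH^r(-,\cO)$. So $(\Res_Iw)_I$ annihilates the image of $\delta$, as required.
\end{proof}

\end{document}
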